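\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain} \numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}


\title[Equiconvergence and Lenard's law]
{Equiconvergence for 1D Schr\"odinger operators and Lenard's law for
impenetrable bosons in a general trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Schr\"odinger operators
$$ h=-\frac{1}{N^2}\frac{d^2}{dx^2}+V(x),\qquad x\in\R, $$
where $V$ is smooth and confining, and the classically allowed region at the
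Fermi level is an interval. We prove that, after an explicit change of
variable, the projection onto the first $N$ eigenfunctions is a
Christoffel--Darboux projection up to an error $O(1/N)$ in the
Hilbert--Schmidt norm. From this we obtain the asymptotics of the one-particle
density matrix of $N$ impenetrable bosons in the trap $V,$ both point-wise and
in operator norm. This proves the formula predicted by Brun and Dubail, and
shows that the largest occupation number is asymptotic to a positive multiple
of $\sqrt N$ in every such trap.
\end{abstract}
\maketitle

\section*{Content}
\begin{enumerate}
\item[Section 1.] Introduction
\item[Section 2.] Preliminaries
\item[Section 3.] Estimates for fluctuations and localization of particles
\item[Section 4.] Equiconvergence
\item[Section 5.] Point-wise asymptotics of the density matrix
\item[Section 6.] Occupation numbers
\item[Section 7.] Comments
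\item[Section 8.] Appendix: Gaussian weight with two zeros
\item[] References
\end{enumerate}

\section{Introduction}

The theory of impenetrable bosons on a line starts with M. Girardeau
\cite{Gi}. He observed that their ground state is the absolute value of the
ground state $\Psi$ of free fermions. The one-particle density matrix of $N$
such bosons is therefore
\begin{equation}\label{rho}
\rho_N(x,y)=N\int_{\R^{N-1}}|\Psi(x,Z)|\,|\Psi(y,Z)|\,dZ .
\end{equation}
Its eigenvalues $n_1\ge n_2\ge\dots$ are the occupation numbers. Their sum is
$N,$ and Bose--Einstein condensation would mean that $n_1$ is of order $N.$

A. Lenard \cite{Le} expressed $\rho_N$ for the gas on a circle as a Toeplitz
determinant and showed that $n_1=O(\sqrt N).$ The point-wise asymptotics of
that determinant is covered by a theorem of H. Widom \cite{Wi}. T. Claeys and
I. Krasovsky \cite{CK} proved that $n_1/\sqrt N$ has the limit conjectured by
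Dyson. For a box with Dirichlet or Neumann walls, the point-wise asymptotics
follows from the work of P. Deift, A. Its and I. Krasovsky \cite{DIK}. For the
harmonic trap, P. Forrester, N. Frankel, T. Garoni and N. Witte \cite{FFGW}
derived the asymptotics of $\rho_N$ and $n_j$ heuristically, and the
point-wise formula follows from I. Krasovsky's theorem \cite{Kr}.

In all these cases the eigenfunctions are weighted polynomials, so $\Psi$ is a
Vandermonde determinant. This structure is absent in a general trap.
M. Rigol and A. Muramatsu \cite{RM} found numerically, on a lattice, that the
law $n_1\sim const\cdot\sqrt N$ does not depend on the shape of the trap.
Y. Brun and J. Dubail \cite{BrD} used conformal field theory to predict the
limit of $\rho_N/\sqrt N$ for a general trap. On the rigorous side,
A. Deleporte and G. Lambert \cite{DL1,DL2} proved local universality and a
central limit theorem for smooth statistics of trapped fermions. Those results
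do not determine $\rho_N,$ which involves a discontinuous multiplicative
statistic with small expectation. We know of no proof of the Brun--Dubail
formula outside the exactly solvable cases, and of no proof of the asymptotics
of $n_1$ even for the harmonic trap.
\bigskip

We study the operators
\begin{equation}\label{h}
h=-N^{-2}\frac{d^2}{dx^2}+V(x)\quad\text{in }L^2(\R).
\end{equation}
Throughout, $V\in C^\infty(\R)$ is real, grows at most polynomially, and tends
to $+\infty$ as $|x|\to\infty.$ With $p=\sqrt{\max(-V,0)},$ we assume that
\begin{equation}\label{V}
\begin{gathered}
V<0\ \text{on }(x_-,x_+),\qquad V>0\ \text{off }[x_-,x_+],\\
V'(x_\pm)\ne0,\qquad \int p\,dx=\pi .
\end{gathered}
\end{equation}
The last condition is a normalization which puts the Fermi level at zero. Any
semiclassical limit with $\hbar N$ fixed takes this form after we add a
constant to the operator and multiply it by a positive constant. No convexity
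or analyticity of $V$ is required.

Let $S_N$ be the projection onto the first $N$ eigenfunctions of $h,$ and let
$\Psi$ be their normalized Slater determinant. We ask two questions.

(i) Can $S_N$ be replaced, with a small error, by a projection onto weighted
polynomials?

(ii) What are the limits of $\rho_N(x,y)/\sqrt N$ and $n_j/\sqrt N$?

To state the answers, set
\begin{equation}\label{theta}
\theta(x)=\omega\int_{x_-}^x\frac{dt}{p(t)},\qquad
\omega=\pi\Big(\int_{x_-}^{x_+}\frac{dt}{p(t)}\Big)^{-1},\qquad
\gamma=\frac{G(3/2)^4}{\pi},
\end{equation}
where $G$ is the Barnes function. Define
\begin{equation}\label{K}
K(x,y)=\gamma\sqrt{\frac\omega2}\;
\frac{\big(\sin\theta(x)\,\sin\theta(y)\big)^{1/4}}
{|\cos\theta(x)-\cos\theta(y)|^{1/2}},\qquad x,y\in(x_-,x_+),
\end{equation}
and $K=0$ elsewhere. Up to notation, this is the kernel of \cite{BrD}. Our
main results (Theorems \ref{EC}, \ref{PW} and \ref{ON}) are the following.

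{\em There is an explicit projection $S_N^0$ onto weighted polynomials of
degree less than $N$ in the variable $z=-\cos\theta(x)$ such that
$$
\|S_N-S_N^0\|_{HS}\le C/N,\qquad
\|S_N-S_N^0\|_{L^2\to L^\infty}\le C/\sqrt N .
$$
Moreover, $\rho_N/\sqrt N\to K$ locally uniformly in $(x_-,x_+)^2$ off the
diagonal, and in the operator norm on $L^2(\R).$ Consequently
$n_j/\sqrt N$ tends to the $j$-th eigenvalue of $K,$ and the limit is positive
for $j=1.$}

The idea of reducing to an explicit model by equiconvergence is taken from
P. Djakov and B. Mityagin \cite{DM}, who
studied point-wise convergence of spectral decompositions of Dirac operators.
They remove the diagonal part of the potential by a multiplier, and the weight
by a change of variable. They then split $S_N-S_N^0$ into a linear term, which
contains every obstruction, and a remainder of higher order, which is
harmless. The resulting equiconvergence carries explicit formulas from the
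model to the perturbed operator. Our potential is not a small perturbation, so
we expand in powers of the fluctuation of the particle density instead. The
weight and the change of variable are chosen to cancel the large linear and
quadratic terms, and the remainder is small compared with the spectral gap.

Section 2 introduces the changes of variable and recalls what is known for the
harmonic trap. Section 3 bounds the fluctuations. Section 4 contains the
expansion and answers question (i). Sections 5 and 6 answer question (ii). In
Section 7 we give a consequence for trapped fermions. One technical estimate
is postponed to the Appendix.

\section{Preliminaries}

Below $N$ is large, and $C,c>0$ do not depend on $N.$ We write $f[s,t]$ and
$f[s,t,r]$ for divided differences, and $\Delta$ for the Vandermonde
determinant. For a configuration of points $t_i$ we put
$\nu=\sum\delta_{t_i}$ and $\nu(f)=\int f\,d\nu.$ On $[-1,1]$ we use the
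probability measures
$$
d\sigma=\frac2\pi\sqrt{1-t^2}\,dt,\qquad
d\alpha=\frac{dt}{\pi\sqrt{1-t^2}} .
$$

1. Spectral facts.

Let $\lambda_1<\lambda_2<\dots$ and $\psi_j$ be the eigenvalues and real
orthonormal eigenfunctions of $h.$ We need three standard consequences of
(\ref{V}); see \cite{HR,PR,DS}. The Bohr--Sommerfeld rule gives
\begin{equation}\label{gap}
|\lambda_N|\le C/N,\qquad \lambda_{N+1}-\lambda_N\ge c/N .
\end{equation}
By Agmon's estimate, for every neighborhood $J$ of $[x_-,x_+]$ and every $q,$
\begin{equation}\label{agmon}
\int_{\R\setminus J}(1+|x|)^qS_N(x,x)\,dx=O(e^{-cN}).
\end{equation}
Finally, for smooth $f$ supported in a fixed compact interval,
\begin{equation}\label{weyl}
\Big|\tr(fS_N)-\frac N\pi\int fp\,dx\Big|\le C\|f\|_{C^k}
\end{equation}
with some $k.$ For each $f$ this is the Weyl formula with sharp remainder at a
regular energy. The uniformity in $f$ follows from the Banach--Steinhaus
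theorem.

Let $H=\sum_i h_{x_i}$ act on antisymmetric functions on $\R^N.$ Its lowest
eigenvalue is $E=\sum_{j\le N}\lambda_j,$ with eigenfunction $\Psi.$ The next
one is $E+\lambda_{N+1}-\lambda_N.$
\bigskip

2. Slater determinants.

An orthogonal projection $\Pi$ of finite rank in $L^2(\R)$ determines a Slater
determinant. We call the probability measure given by its squared modulus the
{\em ensemble of} $\Pi.$ In this ensemble $\E\nu(f)=\tr(f\Pi)$ and
\begin{equation}\label{var}
\Var\nu(f)=\|\Pi^\perp f\Pi\|_{HS}^2
=\frac12\iint|f(s)-f(t)|^2|\Pi(s,t)|^2\,ds\,dt .
\end{equation}
The next lemma is essentially due to J. Breuer and M. Duits \cite{BD}.

\begin{Lemma}\label{mom}
For $q\ge1$ and bounded $f,$
$$
\|\nu(f)-\E\nu(f)\|_{L^q}\le C_q\big(\|f\|_\infty+\|\Pi^\perp f\Pi\|_{HS}\big).
$$
\end{Lemma}

\begin{proof}
We may assume that $f$ is real and that the sum in parentheses is $1.$
Multiplying the measure by $e^{t\nu(f)}$ and normalizing, we get the ensemble
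of the projection $\Pi_t$ onto $e^{tf/2}\operatorname{Ran}\Pi.$ We have
$$
\Pi_t^\perp f\Pi_t=\Pi_t^\perp e^{tf/2}(\Pi^\perp f\Pi)e^{-tf/2}\Pi_t .
$$
Hence $\partial_t^2\log\E e^{t\nu(f)}=\|\Pi_t^\perp f\Pi_t\|_{HS}^2\le
e^{2|t|}.$ This bounds the exponential moments of $\nu(f)-\E\nu(f)$ for
$|t|\le1.$
\end{proof}

For an antisymmetric function $F$ on $\R^N$ put $(A_xF)(Z)=\sqrt NF(x,Z).$ For
real $f$ let $A(f)=\int f(x)A_x\,dx.$ This is the fermionic annihilation
operator, so $\|A(f)\|\le\|f\|.$

\begin{Lemma}\label{eval}
For every $x\in\R$ and every $F$ in the form domain of $H,$
$$
\|A_xF\|^2\le CN\big(\|F\|^2+\langle(H-E)F,F\rangle\big).
$$
\end{Lemma}

\begin{proof}
The numbers $o_j=\|A(\psi_j)F\|^2$ satisfy $o_j\le\|F\|^2$ and
$\sum o_j=N\|F\|^2.$ Therefore
$\sum_{j>N}(\lambda_j-\lambda_N)o_j\le\langle(H-E)F,F\rangle.$ Split
$A_x=\sum\psi_j(x)A(\psi_j)$ at the level $\lambda_j=1.$ Use
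$\|A(f)\|\le\|f\|$ for the lower part and the Cauchy inequality for the upper
part. This gives
$$
\|A_xF\|^2\le2\|F\|^2\sum_{\lambda_j\le1}\psi_j(x)^2+
2\langle(H-E)F,F\rangle\sum_{\lambda_j>1}\frac{\psi_j(x)^2}{\lambda_j-\lambda_N}.
$$
Both sums are at most $C(h+1-\min V)^{-1}(x,x).$ By operator monotonicity this
kernel does not exceed $(1-N^{-2}d^2/dx^2)^{-1}(x,x)=N/2.$
\end{proof}

3. Changes of variable.

Put $z(x)=-\cos\theta(x)$ on $[x_-,x_+].$ Then
\begin{equation}\label{zode}
z'^2V=\omega^2(z^2-1).
\end{equation}
Since $V'(x_+)>0,$ the function
$\xi(x)=\operatorname{sgn}(x-x_+)\big(\omega\int_{x_+}^x|V|^{-1/2}\big)^2$ is
smooth near $x_+,$ and $\xi'>0.$ The formula $z=\cosh\sqrt\xi$ continues $z$
through $x_+$ as a smooth solution of (\ref{zode}) with $z'>0.$ The point
$x_-$ is treated in the same way. We extend $z$ from a neighborhood of
$[x_-,x_+]$ to a diffeomorphism of $\R$ which is affine near $\pm\infty,$ and
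set
$$
\tilde V=\omega^2(z^2-1)/z'^2 .
$$
Thus $\tilde V=V$ near $[x_-,x_+].$

Next let $u(x)$ be the increasing solution of
$$
4u'^2(u^2-1)=\tilde V,\qquad u(x_\pm)=\pm1 .
$$
This is the Langer transformation to the harmonic trap $V_0(u)=4(u^2-1).$ It
exists because $\int p=\pi.$ It is smooth because, for both potentials, the
signed $2/3$ power of the action is a smooth coordinate near a turning point.
Since $\tilde V$ is quadratic near $\pm\infty,$ we have $u'\asymp1.$ The map
$u$ takes $\pi^{-1}p\,dx$ to $\sigma.$

Let $\zeta=z\circ u^{-1}.$ For $0\le\tau\le1$ put
$$
\zeta_\tau(u)=(1-\tau)u+\tau\zeta(u),\qquad
\ell_\tau(u,t)=\log\zeta_\tau[u,t],\qquad \mu_\tau=(\zeta_\tau)_*\sigma,
$$
and define $Q_\tau$ by
\begin{equation}\label{Q}
Q_\tau(\zeta_\tau(u))=2u^2+2\int\ell_\tau(u,t)\,d\sigma(t).
\end{equation}
The functions $\ell_\tau$ are smooth and uniformly bounded. We omit the index
$\tau$ when $\tau=1.$ From the logarithmic potential of $\sigma$ we get, for
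$s=\zeta_\tau(u),$
\begin{equation}\label{eff}
\frac12Q_\tau(s)-\int\log|s-t|\,d\mu_\tau(t)=c_0+\Phi(u).
\end{equation}
Here $c_0$ is a constant, $\Phi=0$ on $[-1,1],$ and
$\Phi(u)=2\int_1^{|u|}\sqrt{t^2-1}\,dt$ outside.

Define $a>0$ by $a(z(x))=z'(x)^2.$ Since $pz'=\omega\sqrt{1-z^2}$ on
$[x_-,x_+],$
\begin{equation}\label{amu}
a\,d\mu=\frac\omega2\,d\sigma .
\end{equation}
Let $m(w)=\int(w-t)^{-1}d\mu(t),$ and let $R(w)=\sqrt{w^2-1}$ be the branch
with $R(w)\sim w$ at infinity. Then
\begin{equation}\label{m}
m(s+i0)=\frac12Q'(s)-\frac{\omega R(s+i0)}{a(s)},\qquad s\in\R .
\end{equation}
Indeed, for $|s|<1$ this follows from (\ref{eff}) and (\ref{amu}). For $|s|>1$
we differentiate (\ref{eff}) and use
$2\sqrt{u^2-1}\,u'/z'=\omega\sqrt{z^2-1}/z'^2.$

We will also use a product formula. Let $\mu^1,\mu^2$ be measures on $[-1,1]$
with bounded densities and with Stieltjes transforms $m_1,m_2.$ Partial
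fractions and the $L^2$-convergence of truncated Hilbert transforms give
\begin{equation}\label{prod}
m_1(w)m_2(w)=\int\frac{\re m_2(t+i0)\,d\mu^1(t)+\re m_1(t+i0)\,d\mu^2(t)}{w-t}.
\end{equation}

4. The harmonic trap.

We quote the following result. Formula (\ref{clt}) is due to K. Johansson
\cite{Jo}. Formula (\ref{fh}) is due to I. Krasovsky \cite{Kr} for $W=0,$ and
in general it is a special case of the theorem of N. Berestycki, C. Webb and
M. D. Wong \cite[Theorem 1.1]{BWW}.

\begin{Theorem}\label{GUE}
Let $\E^{(n)}$ refer to the density on $\R^n$ proportional to
$\Delta(t)^2e^{-2n\sum t_i^2}.$ Let $W\in C_0^\infty(\R)$ be real, and
analytic near $[-1,1].$ Write $W=\sum W_jT_j$ on $[-1,1],$ where $T_j$ are the
Chebyshev polynomials, and put $\mathcal Q(W)=\frac14\sum jW_j^2.$ Then, as
$n\to\infty,$
\begin{equation}\label{clt}
\E^{(n)}e^{\nu(W)}\sim e^{n\sigma(W)+\mathcal Q(W)/2}.
\end{equation}
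Moreover, uniformly on compact subsets of $\{(v,v')\in(-1,1)^2:v\ne v'\},$
\begin{multline}\label{fh}
\E^{(n)}\Big[e^{\nu(W)}\prod_i|t_i-v||t_i-v'|\Big]\sim
\pi\gamma\sqrt n\;\frac{e^{n(v^2+v'^2)}}{(4e)^n}\,
\frac{(1-v^2)^{1/8}(1-v'^2)^{1/8}}{|v-v'|^{1/2}}\\
\times\exp\Big(n\sigma(W)+\frac{\mathcal Q(W)}2+\alpha(W)-\frac{W(v)+W(v')}2\Big).
\end{multline}
\end{Theorem}

We will treat two cases in parallel.

{\em Case I:} $n=N$ and $\beta=0.$

{\em Case II:} $n=N-1$ and $\beta=\frac12(\delta_v+\delta_{v'}).$ The pair
$(v,v')$ may depend on $N,$ but it stays in a compact set of the kind
described in Theorem \ref{GUE}.

In both cases let $\PP_0$ have density on $\R^n$ proportional to
$$
\Delta(u)^2\prod_i\exp\Big(-2Nu_i^2+2\int\log|u_i-t|\,d\beta(t)\Big),
$$
and set
\begin{equation}\label{Y}
Y=\sum_{i\le n}\delta_{u_i}+\beta-N\sigma .
\end{equation}
Notice that $Y(1)=0.$ Let $\Psi^0$ and $\rho_N^0$ denote $\Psi$ and $\rho_N$
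for the potential $V_0.$ In Case I, $\PP_0$ has density $|\Psi^0|^2.$ In Case
II its density is $N|\Psi^0(v,Z)\Psi^0(v',Z)|/\rho^0_N(v,v').$

\begin{Corollary}\label{harm}
In both cases, under $\PP_0,$ the variable $Y(W)$ converges in law to a
centered Gaussian variable with variance $\mathcal Q(W).$ In Case II,
\begin{equation}\label{rho0}
\rho^0_N(v,v')\sim\gamma\sqrt N\,
\frac{(1-v^2)^{1/8}(1-v'^2)^{1/8}}{|v-v'|^{1/2}} .
\end{equation}
\end{Corollary}

\begin{proof}
Case I is (\ref{clt}). In Case II substitute $u_i=t_i\sqrt{n/N}.$ Then
$$
\sum W(u_i)=\sum W(t_i)-\frac1{2n}\sum t_iW'(t_i)+O(1/n).
$$
By (\ref{fh}), $Y(W)$ is asymptotically Gaussian with variance
$\mathcal Q(W)$ and mean $\alpha(W)-\sigma(W)-\frac12\sigma(tW').$ An
integration by parts shows that this mean is zero.

The monic orthogonal polynomial of degree $n$ for the weight $e^{-2Nu^2}$ has
squared norm
$$
h_n=\sqrt{\pi/2N}\;n!\,(4N)^{-n}\sim\pi(n/N)^n(4e)^{-n}.
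$$
By (\ref{rho}), $\rho_N^0(v,v')$ equals $h_n^{-1}e^{-N(v^2+v'^2)}(n/N)^n$
times the left side of (\ref{fh}), taken with $W=0$ at the points
$v\sqrt{N/n}$ and $v'\sqrt{N/n}.$ This gives (\ref{rho0}).
\end{proof}

\section{Estimates for fluctuations and localization of particles}

\begin{Lemma}\label{OP}
Let $n\in\{N-1,N\}$ and $\tau,\varepsilon\in[0,1].$ Let $w_1,w_2\in\mathbb C$
with $|w_1|,|w_2|\le2,$ and put
$$
\Omega(s)=e^{-NQ_\tau(s)}|s-w_1|^\varepsilon|s-w_2|^\varepsilon .
$$
Let $\Pi$ be the projection onto $\{P\sqrt\Omega:\deg P<n\}.$ In its ensemble,
uniformly in all the parameters,

(a) $\Pi(s,s)\le CN^{10}(1+s^2)e^{-2N\Phi(u)},$ where $s=\zeta_\tau(u);$

(b) $\Var\nu(f)\le C\|f'\|_\infty^2;$

(c) $\Var\nu\big((w-s)^{-1}\big)\le(\im w)^{-2}$ for $w\notin\R.$
\end{Lemma}

\begin{proof}
(a) Let $\deg P<n$ and $M=\max_{[-1,1]}|P|e^{-NQ_\tau/2}.$ The function
$\log|P(w)|-N\int\log|w-t|\,d\mu_\tau(t)$ is subharmonic off $[-1,1]$ and
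bounded above. By the maximum principle and (\ref{eff}),
$|P|e^{-NQ_\tau/2}\le Me^{-N\Phi}$ on $\R.$

Take an interval $J\subset[-1,1]$ of length $1/N$ on which $M$ is attained.
The function $NQ_\tau$ has bounded oscillation on $J.$ By Markov's inequality,
$|P|\ge\frac12\max_J|P|$ on a subinterval of length $cN^{-3}.$ Hence
$\int|P|^2\Omega\ge cN^{-9}M^2.$ So each of the orthonormal functions
$\phi_j=P_j\sqrt\Omega,$ $j<n,$ satisfies
$\phi_j^2\le CN^9(1+s^2)e^{-2N\Phi}.$

(b) By (\ref{var}), $\Var\nu(f)\le\|f'\|_\infty^2\|\Pi^\perp s\Pi\|_{HS}^2.$
The last factor equals $\|\Pi^\perp s\phi_{n-1}\|^2,$ which is at most
$\int s^2\phi_{n-1}^2\le C.$

(c) Since $P(s)/(w-s)=P(w)/(w-s)-P[s,w],$ the operator
$\Pi^\perp(w-s)^{-1}\Pi$ has rank at most one. Its Hilbert--Schmidt norm is
therefore equal to its operator norm.
\end{proof}

By (\ref{agmon}) and Lemma \ref{OP}(a), in each ensemble below the probability
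of finding a particle outside a fixed neighborhood of the allowed region is
exponentially small. This remains true with polynomial weights. We will
therefore cut off test functions of polynomial growth without further comment.

Let $\mathcal H_k$ be the Hilbert space of real $2\pi$-periodic distributions
with the norm
$$
\|Y\|_k^2=\sum_{j\in\mathbb Z}(1+j^2)^{-k}|Y(e^{iju})|^2 .
$$
If $Y$ is supported in $[-2,2]$ and $B$ is a smooth function of $r\le3$
variables, then a Fourier expansion gives
\begin{equation}\label{multi}
\Big|\int B\,dY^{\otimes r}\Big|\le C\|B\|_{C^{k'}([-3,3]^r)}\|Y\|_k^r,
\qquad k'=k'(k).
\end{equation}
We say that $Y$ is {\em bounded} if there is $k$ such that
$\E\|Y\|_k^q\le C_q$ for all $q$ and all large $N.$ Suppose the ensemble
satisfies $\Var\nu(f)\le C\|f'\|_\infty^2.$ Then Lemma \ref{mom} gives
\begin{equation}\label{fluct}
\E\|Y-\E Y\|_k^q\le C_q,\qquad k\ge2,
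\end{equation}
so only $\E Y$ remains to be estimated.

\begin{Lemma}\label{bdd}
(a) Under $|\Psi|^2,$ with $u_i=u(x_i),$ the measure $Y$ of Case I is bounded.

(b) Under $\PP_0,$ the measure $Y$ is bounded in both cases.
\end{Lemma}

\begin{proof}
For Lipschitz $f$ the eigenvalue equation gives
$$
\sum_j(\lambda_j-\lambda_k)|\langle f\psi_k,\psi_j\rangle|^2
=N^{-2}\int|f'|^2\psi_k^2 .
$$
Sum over $k\le N.$ The terms with $j\le N$ cancel, and (\ref{gap}) yields
$\|S_N^\perp fS_N\|_{HS}^2\le C\|f'\|_\infty^2.$ The mean of $Y$ is controlled
by (\ref{weyl}). This proves (a). Taking $V=V_0$ we get (b) in Case I. Case II
is proved in the Appendix.
\end{proof}

Write $\ell_\tau(Y,Y)=\iint\ell_\tau\,dY\,dY.$ In both cases define
\begin{equation}\label{Ptau}
d\PP_\tau=Z_\tau^{-1}e^{\ell_\tau(Y,Y)}\,d\PP_0,\qquad
Z_\tau=\E_0e^{\ell_\tau(Y,Y)} .
\end{equation}
If $s_i=\zeta_\tau(u_i),$ then
$$
\exp\sum_{i,j}\ell_\tau(u_i,u_j)=
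\frac{\Delta(s)^2}{\Delta(u)^2}\prod_i\zeta_\tau'(u_i).
$$
Together with (\ref{Q}), this shows that in the variables $s_i$ the measure
$\PP_\tau$ is an ensemble of Lemma \ref{OP}. In Case I we have
$\varepsilon=0.$ In Case II we have $\varepsilon=1,$ $w_1=\zeta_\tau(v)$ and
$w_2=\zeta_\tau(v').$ This way of comparing an ensemble with the Gaussian one
was used by M. Shcherbina \cite{Sh}.

\begin{Proposition}\label{hom}
In both cases $Y$ is bounded under $\PP_1.$ The number $Z_1$ has a finite
positive limit as $N\to\infty,$ and this limit is the same in Cases I and II.
\end{Proposition}

\begin{proof}
By Lemma \ref{bdd}, we may fix $k\ge2$ such that $\E_0\|Y\|_{k-1}^2\le C$ in
both cases. The embedding $\mathcal H_{k-1}\subset\mathcal H_k$ is compact.
So, by Corollary \ref{harm}, under $\PP_0$ the measure $Y$ converges in law in
$\mathcal H_k$ to a centered Gaussian vector $\Gamma,$ which is the same in
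both cases. In particular $\|\E_0Y\|_k\to0.$ After a cutoff, $\ell_\tau$ is a
continuous quadratic form on $\mathcal H_k,$ and it depends continuously on
$\tau.$

{\em Claim.} Suppose that along a sequence $N\to\infty$ we have
$\tau_N\to\tau$ and $\|\E_{\tau_N}Y\|_k\le1.$ Then
$$
Z_{\tau_N}\to\E e^{\ell_\tau(\Gamma,\Gamma)}<\infty,\qquad
\|\E_{\tau_N}Y\|_k\to0 .
$$

Let $\chi$ be continuous and nonincreasing, with $\chi=1$ on $[0,1]$ and
$\chi=0$ on $[2,\infty).$ Let $\chi_L$ be the product of $\chi(\|Y\|_k/L)$ and
the indicator of the event that all $|u_i|\le2.$ By Lemma \ref{OP} and
(\ref{fluct}),
$$
\E_{\tau_N}\|Y\|_k^2\le C,\qquad
\E_{\tau_N}(1-\chi_L)\le CL^{-2}+o(1).
$$
On the other hand, for $F(Y)=1$ and for $F(Y)=Y,$
$$
Z_{\tau_N}\E_{\tau_N}[\chi_LF]=\E_0\big[e^{\ell_{\tau_N}(Y,Y)}\chi_LF\big]
\to\E\big[e^{\ell_\tau(\Gamma,\Gamma)}\chi(\|\Gamma\|_k/L)F(\Gamma)\big].
$$
Take $F=1$ and call the last expectation $z_L.$ Then
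$$
(1-CL^{-2})\limsup Z_{\tau_N}\le z_L\le\liminf Z_{\tau_N}.
$$
One large $L$ shows that $Z_{\tau_N}$ is bounded, and letting $L\to\infty$
gives the first assertion. For $F=Y$ the limit is zero, because $\Gamma$ is
symmetric. Also $\|\E_{\tau_N}(1-\chi_L)Y\|_k\le C/L+o(1)$ by the Cauchy
inequality. The Claim follows.

For fixed $N,$ the function $\tau\mapsto\|\E_\tau Y\|_k$ is continuous, and
for large $N$ it is less than $1$ at $\tau=0.$ If it took the value $1$ for
infinitely many $N,$ the Claim would give a contradiction. Hence
$\|\E_1Y\|_k<1$ for large $N.$ Now apply (\ref{fluct}), and the Claim with
$\tau_N=1.$
\end{proof}

\section{Equiconvergence}

Let $S_N^0$ be the orthogonal projection onto the space
$$
\big\{\sqrt{z'(x)}\,P(z(x))\,e^{-NQ(z(x))/2}:\ \deg P<N\big\}.
$$
Its normalized Slater determinant is
\begin{equation}\label{Xi}
\Xi=const\cdot\prod_{i<j}(z(x_j)-z(x_i))\prod_i\sqrt{z'(x_i)}\,
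e^{-NQ(z(x_i))/2},
\end{equation}
where we take the constant positive. In the variables $u_i$ the measure
$|\Xi|^2$ is $\PP_1$ of Case I. Put $s_i=z(x_i)$ and
$$
X=\sum\delta_{s_i}-N\mu=\zeta_*Y .
$$
The next identity is the central step. For constant $a$ it is the computation
which gives the ground states of Calogero--Sutherland type \cite{Su}.

\begin{Proposition}\label{ident}
There are a number $\mathcal E=\mathcal E_N$ and a function
$a_1\in C_0^\infty(\R),$ independent of $N,$ such that
\begin{equation}\label{HXi}
H\Xi=\Big(\mathcal E+N^{-2}\mathcal R+\sum_i(V-\tilde V)(x_i)\Big)\Xi,
\end{equation}
where
$$
\mathcal R=-\frac13\iiint a[s,t,r]\,dX^{\otimes3}+X(a_1).
$$
\end{Proposition}

\begin{proof}
The unitary substitution $f(x)=\sqrt{z'(x)}F(z(x))$ turns $-d^2/dx^2$ into
$-\partial_sa\partial_s+a_0(s).$ Here $a_0\in C_0^\infty,$ because $z$ is
affine near $\pm\infty.$ The function $\Xi$ becomes a multiple of
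$\Delta(s)\prod e^{-NQ(s_i)/2}.$ Put $b=aQ'/2$ and $\nu=\sum\delta_{s_i}.$ In
the following sums the indices are distinct. Differentiation gives
\begin{multline*}
\Xi^{-1}\sum_i\partial_i\big(a(s_i)\partial_i\Xi\big)=
\sum_{i,j,l}\frac{a(s_i)}{(s_i-s_j)(s_i-s_l)}\\
+\sum_{i,j}\frac{a'(s_i)-2Nb(s_i)}{s_i-s_j}+N^2\nu(b^2/a)-N\nu(b').
\end{multline*}
Symmetrize both sums, restore the diagonal terms, and use the relation
$a[s,s,t]+a[s,t,t]=a'[s,t].$ The two sums become, respectively,
\begin{gather*}
\frac13\iiint a[s,t,r]\,d\nu^{\otimes3}-\frac12\iint a'[s,t]\,d\nu^{\otimes2}
+\frac13\nu(a''),\\
\iint\Big(\frac12a'-Nb\Big)[s,t]\,d\nu^{\otimes2}-\frac12\nu(a'')+N\nu(b').
\end{gather*}
So the whole expression equals
\begin{equation}\label{loc}
\frac13\iiint a[s,t,r]\,d\nu^{\otimes3}-N\iint b[s,t]\,d\nu^{\otimes2}
+N^2\nu(b^2/a)-\frac16\nu(a'').
\end{equation}
We substitute $\nu=N\mu+X$ and collect the powers of $X,$ keeping in mind that
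$X(1)=0.$ Below $m$ and $R$ are evaluated at $s+i0.$

{\em The quadratic term.} Let $g(s)=\int a[s,t]\,d\mu(t).$ By (\ref{amu}) and
(\ref{m}),
$$
g=am-\omega(s-R)=b-\omega s .
$$
Since $\int a[s,t,r]\,d\mu(r)=g[s,t],$ the quadratic term is
$$
N\iint(g-b)[s,t]\,dX^{\otimes2}=-N\omega X(1)^2=0 .
$$

{\em The linear term.} Apart from $-\frac16X(a''),$ it is $N^2X(\Lambda),$
where
$$
\Lambda(s)=\int(g-2b)[s,t]\,d\mu(t)+\frac{b^2}a
=\frac{b^2}a-\omega-\int b[s,t]\,d\mu(t).
$$
Apply (\ref{prod}) to $\mu$ and $a\mu.$ By (\ref{amu}) and (\ref{m}) it reads
$$
\omega(w-R(w))\,m(w)=\int\frac{\omega t+b(t)}{w-t}\,d\mu(t),
$$
that is, $\int b(t)(w-t)^{-1}d\mu(t)=\omega-\omega R(w)m(w).$ Since
$m=(b-\omega R)/a$ on $\R,$ we obtain
$$
\int b[s,t]\,d\mu(t)=(b+\omega R)m-\omega
=\frac{b^2-\omega^2(s^2-1)}a-\omega .
$$
Thus $\Lambda(s)=\omega^2(s^2-1)/a(s),$ which is $\tilde V$ written in the
variable $s.$

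Multiplying (\ref{loc}) by $-N^{-2}$ and adding
$\sum V(x_i)+N^{-2}\nu(a_0),$ we arrive at (\ref{HXi}) with $a_1=a_0+a''/6.$
\end{proof}

Let $\rho^\Xi_N$ be defined by (\ref{rho}) with $\Xi$ in place of $\Psi.$

\begin{Theorem}\label{EC}
Under the assumptions (\ref{V}), with a suitable sign of $\Psi,$
\begin{equation}\label{ec1}
\|\Psi-\Xi\|\le C/N,\qquad \sup_x\|A_x(\Psi-\Xi)\|\le C/\sqrt N .
\end{equation}
Consequently,
\begin{equation}\label{ec2}
\|S_N-S_N^0\|_{HS}\le C/N,\qquad
\|S_N-S_N^0\|_{L^2\to L^\infty}\le C/\sqrt N,
\end{equation}
and both the operator norm of $\rho_N-\rho_N^\Xi$ and the supremum of its
kernel are $O(1).$
\end{Theorem}

\begin{proof}
We always have $|\mathcal R|\le CN^3.$ If all $|u_i|\le2,$ then
$|\mathcal R|\le C(1+\|Y\|_k)^3$ by (\ref{multi}). Lemma \ref{bdd}(a) and
Proposition \ref{hom} show that $\E\mathcal R^2\le C$ under both $|\Psi|^2$
and $|\Xi|^2.$ The term with $V-\tilde V$ in (\ref{HXi}) is exponentially
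small in mean square under both measures. Hence
\begin{equation}\label{quasi}
\|(H-\mathcal E)\Xi\|\le CN^{-2},
\end{equation}
and in particular $E\le\mathcal E+CN^{-2}.$

For the opposite inequality we use positivity. In the chamber
$x_1<\dots<x_N$ the function $\Xi$ is smooth and positive. Therefore
$$
\int|\nabla\phi|^2\ge-\int\phi^2\,\frac{\nabla^2\Xi}{\Xi}
$$
for real test functions $\phi$ supported in the chamber. By (\ref{HXi}), the
quotient $\nabla^2\Xi/\Xi$ is continuous up to the boundary and grows
quadratically. The function $\Psi$ vanishes on the boundary and decays
exponentially, so the inequality extends to $\phi=\Psi.$ This gives
$$
E\ge\int\frac{H\Xi}{\Xi}\,\Psi^2\ge\mathcal E-CN^{-2}.
$$
So (\ref{quasi}) holds with $E$ in place of $\mathcal E.$ By (\ref{gap}), $H$
has a gap of size at least $c/N$ above $E,$ and the first estimate in
(\ref{ec1}) follows. Moreover,
$$
\langle(H-E)(\Xi-\Psi),\Xi-\Psi\rangle\le\|(H-E)\Xi\|\,\|\Xi-\Psi\|\le CN^{-3}.
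$$
Now Lemma \ref{eval} gives the second estimate in (\ref{ec1}), together with
\begin{equation}\label{diag}
\|A_x\Psi\|^2+\|A_x\Xi\|^2\le CN .
\end{equation}

If $\vartheta_i$ are the angles between the ranges of $S_N$ and $S_N^0,$ then
$\langle\Psi,\Xi\rangle=\prod\cos\vartheta_i.$ Thus
$$
\|S_N-S_N^0\|_{HS}^2=2\sum\sin^2\vartheta_i\le-4\log\langle\Psi,\Xi\rangle
\le CN^{-2}.
$$
For real $f$ we have $(S_Nf)(x)=\langle A_x\Psi,A(f)\Psi\rangle.$ Also
$\rho_N(x,y)=\langle|A_x\Psi|,|A_y\Psi|\rangle,$ and the same formulas hold
for $\Xi.$ Hence (\ref{ec1}) and (\ref{diag}) give the second estimate in
(\ref{ec2}) and the bound for the kernel of $\rho_N-\rho_N^\Xi.$

Finally, $\rho_N=NTT^*,$ where $T$ is the integral operator with kernel
$|\Psi(x,Z)|,$ and $\|T\|_{HS}=1.$ So
$\|\rho_N-\rho_N^\Xi\|\le2N\|\Psi-\Xi\|\le C.$
\end{proof}

\section{Point-wise asymptotics of the density matrix}

\begin{Theorem}\label{PW}
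Under the assumptions (\ref{V}), $\rho_N(x,y)/\sqrt N\to K(x,y)$ uniformly on
compact subsets of $\{(x,y)\in(x_-,x_+)^2:x\ne y\}.$
\end{Theorem}

\begin{proof}
By Theorem \ref{EC} we may replace $\rho_N$ by $\rho_N^\Xi.$ Let $(x,y)$ run
through an arbitrary sequence in a compact set of this kind, and put $v=u(x),$
$v'=u(y).$ Denote by $Z^{I}$ and $Z^{II}$ the values of $Z_1$ in the two
cases. By (\ref{Ptau}), in the variables $u_i$ we have
$$
|\Xi|=(Z^I)^{-1/2}\,|\Psi^0|\,e^{\ell(Y,Y)/2}.
$$
Given $u_1,\dots,u_{N-1},$ let $Y$ be the measure (\ref{Y}) of Case II, and
let $\kappa=\frac12(\delta_v-\delta_{v'}).$ If we add the point $v$ or $v'$ to
the configuration, the corresponding measure of Case I is $Y+\kappa$ or
$Y-\kappa.$ We have
$$
\tfrac12\ell(Y+\kappa,Y+\kappa)+\tfrac12\ell(Y-\kappa,Y-\kappa)
=\ell(Y,Y)+\ell(\kappa,\kappa).
$$
Computing $\ell(\kappa,\kappa),$ we obtain the exact formula
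$$
\rho_N^\Xi(x,y)=\sqrt{u'(x)u'(y)}\;\rho_N^0(v,v')
\Big(\frac{\zeta'(v)\zeta'(v')}{\zeta[v,v']^2}\Big)^{1/4}\frac{Z^{II}}{Z^I}.
$$
The last factor tends to $1$ by Proposition \ref{hom}. Insert (\ref{rho0}).
The singular factors combine to $|z(x)-z(y)|^{-1/2}.$ Each of the two points
contributes
$$
u'^{1/2}(1-u^2)^{1/8}\zeta'^{1/4}=(pz'/2)^{1/4}
=\Big(\frac\omega2\sin\theta\Big)^{1/4},
$$
because $2u'\sqrt{1-u^2}=p$ and $\zeta'u'=z'.$ The result is (\ref{K}).
\end{proof}

\section{Occupation numbers}

To pass to eigenvalues we must control the kernel near the diagonal and near
the turning points, with no loss of even a logarithm. Let $\hat\rho$ be the
operator $\rho_N^\Xi$ written in the variable $s=z(x).$

\begin{Proposition}\label{unif}
There is $c_1>0$ with the following property. If
$$
\delta:=1-|s_1|\ge N^{-3/5},\qquad 0<d:=|s_1-s_2|\le c_1\delta,
$$
then $\hat\rho(s_1,s_2)\le C\sqrt N\,\delta^{1/4}d^{-1/2}.$
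\end{Proposition}

We move the points $s_1,s_2$ into the complex plane and use a loop equation.
A related method for ensembles without singular factors is developed by
P. Bourgade, K. Mody and M. Pain \cite{BMP}.

\begin{proof}
Let $\mu(s)$ denote the density of $\mu.$ Suppose $w=s+iy,$ where $y>0$ and
$|w-s_1|\le\delta/2.$ Then $\mu(s)\asymp\sqrt\delta,$ and
\begin{equation}\label{mloc}
|m'(w)|\le C\delta^{-1/2},\qquad
m(w)=\tfrac12Q'(s)-i\pi\mu(s)+O(y\delta^{-1/2}).
\end{equation}
Indeed, $m'(w)=-\frac\omega2\int a(t)^{-1}(w-t)^{-2}d\sigma(t)$ by
(\ref{amu}). Replacing $1/a$ by its tangent line at $s$ changes this by
$O(1),$ and the remaining integrals are explicit. The second formula then
follows from (\ref{m}).

Put $\eta_0=C_0/(N\sqrt\delta),$ where the large constant $C_0$ is fixed
below. For large $N$ we have $\eta_0\le c_1\delta.$

{\em Step 1: reduction to a differential inequality.}
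Let $w_r=s_r+i\eta$ for $r=1,2,$ and let $U(w)=c_0+\int\log|w-t|\,d\mu(t).$
Let $\mathcal Z$ be the integral of $\Delta^2\prod e^{-NQ}$ over $\R^N.$ Define
$$
F(\eta)=\frac{Ne^{-N(U(w_1)+U(w_2))}}{\mathcal Z}
\int_{\R^{N-1}}\Delta(t)^2\prod_i|w_1-t_i||w_2-t_i|e^{-NQ(t_i)}\,dt .
$$
By (\ref{eff}), $F(0)=\hat\rho(s_1,s_2).$ The integral increases with $\eta,$
and $\partial_\eta U(w_r)=-\im m(w_r)\le C\sqrt\delta.$ Hence
\begin{equation}\label{F0}
\hat\rho(s_1,s_2)\le CF(\eta_0).
\end{equation}

Next we show that
\begin{equation}\label{F1}
F(\eta)\le1/(\pi\eta).
\end{equation}
By the Cauchy inequality it is enough to consider $w_1=w_2=w.$ In that case
$F=e^{-2NU(w)}\sum_{j<N}|P_j(w)|^2,$ where $P_j$ are the orthonormal
polynomials for the weight $e^{-NQ}.$ The sum is the maximum of $|P(w)|^2$
over polynomials of degree less than $N$ and of norm one. For such $P,$ the
function
$$
P(w)\exp\Big(-Nc_0-N\int\log(w-t)\,d\mu(t)\Big)
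$$
is analytic off $[-1,1]$ and vanishes at infinity. Its boundary values have
modulus $|P|e^{-NQ/2}.$ Cauchy's formula bounds its modulus at $w$ by
$(\pi\eta)^{-1/2},$ which proves (\ref{F1}).

If $d\le\eta_0,$ then (\ref{F0}) and (\ref{F1}) already give the result. From
now on let $\eta_0\le\eta\le d.$ Let $\E$ refer to the ensemble of Lemma
\ref{OP} with $n=N-1,$ $\tau=\varepsilon=1$ and our points $w_1,w_2.$ Put
$$
M(w)=\E\,\nu\big((w-t)^{-1}\big),\qquad D(w)=M(w)-Nm(w).
$$
Then
\begin{equation}\label{F2}
\partial_\eta\log F=-\im D(w_1)-\im D(w_2).
\end{equation}

{\em Step 2: smooth statistics.}
Let $X=\nu-N\mu.$ We claim that, for some $k,$
\begin{equation}\label{smooth}
|\E X(f)|\le C\log(e/\eta)\,\|f\|_{C^k}.
\end{equation}
Let $\varepsilon$ vary from $0$ to $1.$ For $\varepsilon=0$ the projection
differs from that of Case I by a projection of rank one, so Proposition
\ref{hom} gives the bound $C\|f\|_{C^k}.$ The derivative of $\E X(f)$ in
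$\varepsilon$ is the covariance of $\nu(f)$ and $\nu(f_\eta),$ where
$f_\eta(t)=\log|t-w_1||t-w_2|.$ The function $f_1$ is Lipschitz, and
$\partial_\eta f_\eta=-\im\sum_r(w_r-t)^{-1}.$ By Lemma \ref{OP}(b),(c), the
standard deviation of $\nu(f_\eta)$ is at most $C\log(e/\eta).$ Together with
Lemma \ref{OP}(b) for $f,$ this proves (\ref{smooth}).

{\em Step 3: the loop equation.}
Let $\mathcal W$ be the union of the two discs $|w-w_r|\le\eta/2.$ Fix
$w=s+iy\in\mathcal W.$ Integrating by parts with the vector field
$\sum_i(w-t_i)^{-1}\partial_i,$ we get
\begin{equation}\label{loop}
\E\Big[\nu\Big(\frac1{w-t}\Big)^2\Big]-N\,\E\,\nu\Big(\frac{Q'(t)}{w-t}\Big)
+\frac12\sum_{w'}M[w,w']=0,
\end{equation}
where $w'$ runs over $w_1,\bar w_1,w_2,\bar w_2.$ By Lemma \ref{OP}(c), the
first term is $M(w)^2+O(\eta^{-2}).$

Let $T$ be the Taylor polynomial of $Q'$ at $s,$ of degree $k.$ The function
$t\mapsto(Q'(t)-T(w))/(w-t)$ is bounded in $C^k$ on compact sets, uniformly in
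$w.$ Also $\int Q'(t)(w-t)^{-1}d\mu=m(w)^2$ by (\ref{prod}) and (\ref{m}). So
(\ref{smooth}) gives
$$
\E\,\nu\Big(\frac{Q'(t)}{w-t}\Big)=Nm(w)^2+T(w)D(w)+O(\log(e/\eta)).
$$
With $B=T(w)-2m(w),$ equation (\ref{loop}) becomes
\begin{equation}\label{quad}
D(w)\big(NB-D(w)\big)=\frac12\sum_{w'}M[w,w']
+O\big(\eta^{-2}+N\log(e/\eta)\big).
\end{equation}
By (\ref{mloc}), $B=2\pi i\mu(s)+O(\eta\delta^{-1/2}).$ Since $\im M(w)<0,$ for
small $c_1$ we have
$$
\im(NB-D(w))\ge N\im(T(w)-m(w))\ge cN\sqrt\delta .
$$

Let $D_*=\max_{\mathcal W}|D|.$ We have
$\E\nu(|w-t|^{-2})=|\im M(w)|/|\im w|,$ so the Cauchy inequality gives
$|M[w,w']|\le C(N\sqrt\delta+D_*)/\eta.$ Thus (\ref{quad}) implies
$$
cN\sqrt\delta\,D_*\le C\Big(\frac{N\sqrt\delta+D_*}\eta+\frac1{\eta^2}
+N\log\frac e\eta\Big).
$$
Recall that $N\sqrt\delta\,\eta\ge C_0$ and $\eta\le\delta.$ Fixing $C_0$
large enough, we obtain $D_*\le C/\eta,$ and hence $|D'(w_r)|\le C/\eta^2.$

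{\em Step 4: the main term.}
Take $w=w_1$ in (\ref{quad}). By Step 3 and (\ref{mloc}),
\begin{gather*}
M[w_1,\bar w_1]=\frac{\im M(w_1)}\eta
=-\frac{N\pi\mu(s_1)}\eta+O(N\delta^{-1/2}+\eta^{-2}),\\
M[w_1,w_1]=O(N\delta^{-1/2}+\eta^{-2}),\qquad
|M[w_1,w_2]|+|M[w_1,\bar w_2]|\le CN\sqrt\delta/d .
\end{gather*}
Move $D(w_1)^2=O(\eta^{-2})$ to the right side and divide by $NB.$ Since
$\eta\le d\le\delta,$ we get
$$
D(w_1)=\frac i{4\eta}+O\Big(\frac1d+\frac1{N\sqrt\delta\,\eta^2}
+\frac{\log(e/\eta)}{\sqrt\eta}\Big).
$$
The same holds for $w_2.$ The integral of the error over $[\eta_0,d]$ is
bounded. So (\ref{F2}) gives $F(\eta_0)\le CF(d)\sqrt{d/\eta_0}.$ By
(\ref{F0}) and (\ref{F1}), $\hat\rho(s_1,s_2)\le C(\eta_0d)^{-1/2},$ which is
the required estimate.
\end{proof}

\begin{Theorem}\label{ON}
Under the assumptions (\ref{V}), $\rho_N/\sqrt N\to K$ in the operator norm on
$L^2(\R).$ The operator $K$ is compact and nonnegative. If
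$\kappa_1\ge\kappa_2\ge\dots$ are its eigenvalues, then $\kappa_1>0$ and
$$
\lim_{N\to\infty}n_j/\sqrt N=\kappa_j,\qquad j=1,2,\dots
$$
\end{Theorem}

\begin{proof}
By Theorem \ref{EC} it is enough to consider $\hat\rho.$ Let $\hat K$ be the
operator $K$ in the variable $s.$ Its kernel is supported in $[-1,1]^2$ and is
at most $C|s-t|^{-1/2},$ so $\hat K$ is compact.

For a set $J\subset\R$ let $q(J)=\|1_J\hat\rho1_J\|.$ Since $\hat\rho\ge0,$ we
have $q(J)=\|\hat\rho^{1/2}1_J\hat\rho^{1/2}\|,$ so $q$ is subadditive. Also
$q(J)\le\int_J\hat\rho(s,s)\,ds.$

By (\ref{diag}), $\hat\rho(s,s)\le CN.$ For $|s|\ge1+N^{-3/5}$ we have
$N\Phi\ge cN^{1/10},$ so by Lemma \ref{OP}(a) this region has trace $o(1).$
Therefore
$$
q\big(\{|s|\ge1-N^{-3/5}\}\big)\le CN^{2/5}.
$$
Split the set $\{N^{-3/5}\le1-|s|\le\epsilon\}$ into dyadic zones, on each of
which $1-|s|$ is comparable to some $\delta.$ Each zone is a union of a
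bounded number of intervals on which Proposition \ref{unif} applies. By the
Schur test, each of these intervals has $q\le C\sqrt N\delta^{3/4}.$ Summing
over the zones, we find for $J_\epsilon=\{|s|\ge1-\epsilon\}$ that
$$
q(J_\epsilon)\le C\sqrt N\epsilon^{3/4}+CN^{2/5},\qquad 0<\epsilon\le1 .
$$
The case $\epsilon=1$ gives $\|\hat\rho\|\le C\sqrt N.$ Hence
$$
\limsup_{N\to\infty}N^{-1/2}\|\hat\rho1_{J_\epsilon}\|\le C\epsilon^{3/8}.
$$
By compactness, $\|\hat K1_{J_\epsilon}\|\to0$ as $\epsilon\to0.$

It remains to consider the square $[-1+\epsilon,1-\epsilon]^2$ for fixed
$\epsilon.$ For small $\epsilon'>0,$ Proposition \ref{unif} and the Schur test
show that the part of the kernel $\hat\rho/\sqrt N-\hat K$ with
$|s-t|\le\epsilon'$ has operator norm at most $C\sqrt{\epsilon'}.$ The
remaining part tends to zero uniformly, by Theorem \ref{PW}. This proves the
norm convergence.

As a limit of nonnegative operators, $K$ is nonnegative, and clearly $K\ne0.$
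The convergence of eigenvalues follows from the min-max principle.
\end{proof}

\section{Comments}

Theorem \ref{EC} says that the positions of $N$ fermions in the trap $V$ have,
up to $O(1/N)$ in total variation, the law of the eigenvalues of a unitary
invariant random matrix in the variable $z.$ Combined with Proposition
\ref{hom}, it transfers results from the Gaussian unitary ensemble.

\begin{Corollary}
Let $\mathcal A_N\subset\R^N$ be Borel sets. The probability that
$(u(x_i))_{i\le N}\in\mathcal A_N$ under $|\Psi|^2$ tends to $1$ if and only
if $\PP_0(\mathcal A_N)\to1$ in Case I.
\end{Corollary}

\begin{proof}
By Theorem \ref{EC} we may replace $|\Psi|^2$ by $\PP_1.$ By Lemma \ref{bdd},
Proposition \ref{hom} and (\ref{multi}), the logarithm of $d\PP_1/d\PP_0$ is
bounded in probability under both measures.
\end{proof}

For example, T. Claeys, B. Fahs, G. Lambert and C. Webb \cite{CFLW} proved
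that under $\PP_0$ the maximum of $|Y((-\infty,u])|$ over $u,$ divided by
$\log N,$ tends to $1/\pi$ in probability. So for fermions in any trap
satisfying (\ref{V}),
$$
\frac1{\log N}\max_x\Big|\#\{i:x_i\le x\}-\frac N\pi\int_{-\infty}^xp\,dt\Big|
\to\frac1\pi\qquad\text{in probability.}
$$

The assumptions (\ref{V}) allow any number of local wells, provided that the
barriers between them lie below the Fermi level. We do not treat a
disconnected allowed region. In that case the gap (\ref{gap}) may close, and
the variable $z$ is not available. Bosons with a finite contact interaction
are not covered either.

\section{Appendix: Gaussian weight with two zeros}

Here we prove Lemma \ref{bdd}(b) in Case II. By Lemma \ref{OP}(b) and
(\ref{fluct}), it is enough to show that, for some $k,$
\begin{equation}\label{app}
|\E_0Y(f)|\le C\|f\|_{C^k}.
\end{equation}

We start with a rough bound. Let $\E^v$ refer to the probability density
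proportional to $|\Psi^0(v,Z)|^2.$ This is the ensemble of the projection onto
the functions in the range of $S_N$ (for $V=V_0$) which vanish at $v.$ That
projection differs from $S_N$ by a projection of rank one. So Case I and Lemma
\ref{mom} give $\E^v|Y(f)|^4\le C\|f\|_{C^k}^4.$ By the Cauchy inequality,
Lemma \ref{eval} and (\ref{rho0}),
\begin{equation}\label{rough}
\E_0|Y(f)|^2\le\frac{\|A_v\Psi^0\|\,\|A_{v'}\Psi^0\|}{\rho_N^0(v,v')}
\big(\E^v|Y(f)|^4\big)^{1/2}\le C\sqrt N\,\|f\|_{C^k}^2 .
\end{equation}

We improve this by Johansson's loop equation \cite{Jo}. Put
$$
(\mathcal D\xi)(s)=2\int\xi[s,t]\,d\sigma(t)-4s\xi(s),\qquad
\xi_f(s)=-\frac14\int f[s,t]\,d\alpha(t).
$$
Let $U_j$ be the Chebyshev polynomials of the second kind. For $f=T_j$ with
$j\ge1$ we have $\xi_f=-U_{j-1}/4$ and $\mathcal D\xi_f=T_j.$ Therefore
$\mathcal D\xi_f=f-\alpha(f)$ on $\R$ for all polynomials $f,$ and by
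approximation for all smooth $f.$

Let $l$ be the affine function which agrees with $\xi_f$ at $v$ and $v',$ and
put $\xi=\xi_f-l.$ Since $\xi(v)=\xi(v')=0,$ integration by parts with the
vector field $\sum\xi(u_i)\partial_i$ gives
$$
\E_0\Big[\iint\xi[s,t]\,d\nu^{\otimes2}-4N\nu(s\xi)
+\int(\xi[t,v]+\xi[t,v'])\,d\nu(t)\Big]=0 .
$$
Substitute $\nu=N\sigma+Y-\beta.$ The terms of order $N^2$ cancel, and we are
left with
$$
N\,\E_0Y(\mathcal D\xi)=\iint\xi[s,t]\,d\beta^{\otimes2}
-\E_0\iint\xi[s,t]\,dY^{\otimes2}.
$$
By (\ref{rough}) and (\ref{multi}), the right side is
$O(\sqrt N\|f\|_{C^k}),$ with a larger $k.$

Since $Y(1)=0,$ we have $Y(f)=Y(\mathcal D\xi)+Y(\mathcal Dl).$ Here
$\mathcal Dl$ is a quadratic polynomial whose coefficients are
$O(\|f\|_{C^2}).$ The variables $Y(s)$ and $Y(s^2)$ converge in law by
Corollary \ref{harm}, and they have bounded variances by Lemma \ref{OP}. Hence
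their means are bounded. This proves (\ref{app}). \qed

\end{document}
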